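\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate[1]{label=(\roman*),leftmargin=*}

\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Lift}{\mathrm{Lift}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\cosk}{\mathrm{cosk}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Pro}{\mathrm{Pro}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfC}{\mathbf{C}}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
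\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{nconvention}{Convention}
\theoremstyle{remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{Embedding calculus in handle codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that embedding calculus converges for codimension zero embeddings of a compact manifold triad of dimension at least six, as soon as the free part of its boundary has the same fundamental groupoid as the manifold. This removes the hypothesis on the second Stiefel--Whitney class from a convergence theorem of Krannich and Kupers. In handle codimension two the remaining hypothesis is also necessary, so it characterises the triads for which the calculus converges for all targets. The proof rests on a descent theorem for moduli spaces of manifolds along the attachment of a $2$-handle, which we derive from the stable homology of these moduli spaces.
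\end{abstract}
\maketitle

Let $M$ be a compact smooth $d$-manifold whose boundary is divided into two codimension $0$ submanifolds $\partial_0M$ and $\partial_1M$. Let $e\colon\partial_0M\hookrightarrow\partial N$ be an embedding into the boundary of a smooth $d$-manifold $N$, which need not be compact. Embedding calculus \cite{We1,GW} approximates the space of embeddings that extend $e$ by a tower built from configuration spaces, and one says that it \emph{converges} if the resulting map
\begin{equation}\label{equ:approx}
\Emb(M,N)\longrightarrow T_\infty\Emb(M,N)=\lim\nolimits_kT_k\Emb(M,N)
\end{equation}
is an equivalence. Goodwillie, Klein, and Weiss \cite{GW,GK} proved convergence when $M$ has \emph{handle dimension} at most $d-3$, meaning that it can be built on $\partial_0M$ from handles of index $\le d-3$. For $d\ge5$, Krannich and Kupers \cite[Theorem B]{KK} weakened this assumption to the following two conditions, which together say that $\partial_1M\subset M$ is an equivalence on tangential $2$-types:
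\begin{enumerate}[label=(\alph*)]
\item the inclusion $\partial_1M\subset M$ is an equivalence on fundamental groupoids,
\item on each component, $w_2$ vanishes on $\pi_2(M)$ if it vanishes on $\pi_2(\partial_1M)$.
\end{enumerate}
Under (a), one can build $M$ on $\partial_1M$ from handles of index $\ge2$, with the $2$-handles attached along nullhomotopic circles. Condition (b) allows one to give these circles the untwisted framing. The $2$-handles can then be cancelled by $3$-handles, and this is how convergence is proved. A twisted $2$-handle cannot be cancelled. Our main result is that (b) is superfluous all the same.

\begin{bigthm}\label{thm:convergence}
Let $d\ge6$ and assume that $\partial_1M\subset M$ is an equivalence on fundamental groupoids.
\begin{enumerate}
\item The map \eqref{equ:approx} is an equivalence for all $N$ and $e$.
\item If $M$, $N$, and $e$ are only topological and $N$ is smoothable, then the same holds for the topological embedding calculus of \cite{KK}.
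\end{enumerate}
\end{bigthm}

In handle codimension two, no further weakening is possible.

\begin{bigthm}\label{thm:sharp}
Let $d\ge5$. If $\pi_1(\partial_1M)\to\pi_1(M)$ fails to be injective at some basepoint, then there is a compact $N\supset M$ for which \eqref{equ:approx} is not an equivalence.

Consequently, if $d\ge6$ and $M$ has handle dimension at most $d-2$, then \eqref{equ:approx} is an equivalence for all $N$ and $e$ if and only if $\partial_1M\subset M$ is an equivalence on fundamental groupoids.
\end{bigthm}

\begin{nrem}Three questions are not settled here.
\begin{enumerate}
\item We do not remove condition (b) for $d=5$. In odd dimensions we use a theorem of Lobo Fernandes \cite{LF} that starts in dimension $7$, as well as our own result in dimension $d-1$.
\item Theorem \ref{thm:sharp} says nothing if $\partial_1M\subset M$ is injective on fundamental groups without being an equivalence on fundamental groupoids. Such $M$ have handle dimension at least $d-1$.
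\item The smoothability assumption in Theorem \ref{thm:convergence} (ii) is retained from \cite{KK}.
\end{enumerate}
\end{nrem}

\subsection*{Two consequences}The first concerns embeddings of geometric codimension two.

\begin{bigcor}\label{cor:codim2}
Let $d\ge6$, let $M$ be a closed connected smooth $(d-2)$-manifold, and let $\xi$ be a $2$-plane bundle over $M$ whose Euler class maps $\pi_2(M)$ onto $\bfZ$. Then for every smooth $d$-manifold $N$, the map \eqref{equ:approx} is an equivalence on the components with normal bundle $\xi$.
\end{bigcor}

This applies to $\bfC P^k\subset\bfC P^{k+1}$ for all $k\ge2$, whereas \cite[Section 6.1.2]{KK} requires $k$ to be even. The second consequence concerns the loop space of the Disc-structure space, which by \cite[Theorem A]{KKDisc} depends only on the dimension and the tangential $2$-type.

\begin{bigcor}\label{cor:disc}
For a compact connected smooth manifold $V$ of dimension $d\ge6$, the fibre of $\Diff_\partial(V)\to T_\infty\Emb_\partial(V,V)$ over the identity depends only on $d$, on $\pi_1(V)$, and on $w_1\colon\pi_1(V)\to\bfZ/2$.
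\end{bigcor}

\subsection*{Descent along a $2$-handle}
Let $P$ be a closed $(d-1)$-manifold containing a nullhomotopic circle with an arbitrary framing. Write $\cM(P)^s$ for the moduli space of compact manifolds whose boundary is the result of surgery on $s+1$ parallel copies of this circle. These spaces form a cosimplicial space, augmented by the moduli space $\cM(P)^{-1}=\bigsqcup_{V}\mathrm{BDiff}_\partial(V)$ of nullbordisms of $P$. Its cofaces attach $2$-handles and its codegeneracies attach $3$-handles. Theorem \ref{thm:convergence} follows quickly from the next result.

\begin{bigthm}\label{thm:descent}
For $d\ge6$, the map from $\cM(P)^{-1}$ to the tower $\{\Tot_r\cM(P)\}_r$ is a pro-equivalence, uniformly in $P$. In particular, $\cM(P)^{-1}\simeq\Tot\,\cM(P)$.
\end{bigthm}

The idea of the proof is as follows. After stabilisation, moduli spaces of manifolds map acyclically to infinite loop spaces of Thom spectra, by work of Galatius and Randal-Williams \cite{GRW} in even dimensions and of Lobo Fernandes \cite{LF} in odd ones. Thom spectra satisfy descent whatever the framing is, so it remains to treat the acyclic fibres. Homology does not commute with totalisation in general. We use multiple disjunction for the $3$-handles to show that for these fibres it does.

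\subsection*{Earlier work}
Besides \cite{KK}, examples of convergence in handle codimension two were found by Knudsen and Kupers \cite{KnK}. Using a cancelling handle to write a space of embeddings as a loop space, as we do in Lemma \ref{lem:middle}, is an idea of Cerf that was developed by Kosanovi\'c and Teichner \cite{KT}. Embedding calculus was first played off against the stable homology of moduli spaces by Weiss \cite{We2}; see also \cite{Ku1}. Proposition \ref{prop:bousfield} is a variant of a convergence theorem of Bousfield \cite{Bo}, and the iterated commutators in the proof of Theorem \ref{thm:sharp} are familiar from the theory of finite type knot invariants. The convergence problem is surveyed in \cite{Ku2}, and a new proof of the theorem in handle codimension three is outlined in \cite{JS}.

\section{Descent for cosimplicial spaces}\label{sec:cosimplicial}
This section is purely homotopy-theoretic. We define descent in Section \ref{sec:pro}, study cosimplicial acyclic spaces in Section \ref{sec:acyclic}, and derive a criterion for descent in Section \ref{sec:criterion}.

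\begin{nconvention}
Diagrams, limits, colimits, and fibres are meant $\infty$-categorically. A map is $k$-connected if its fibres are $(k-1)$-connected, and for cubes we use the terminology of \cite{G2}. Manifolds are smooth unless we say otherwise, and corners are rounded without comment.
\end{nconvention}

\subsection{Descent}\label{sec:pro}
A tower of maps $A_r\to B_r$ is a \emph{pro-equivalence} if for all $j$ and $r$ there is an $r'\ge r$ such that every map of pairs $(D^i,\partial D^i)\to(B_{r'},A_{r'})$ with $i\le j$ can be compressed into $A_r$ after mapping it to $(B_r,A_r)$. Equivalently, for each $j$ the tower is pro-isomorphic to a tower of $j$-connected maps. These are the usual weak equivalences of towers \cite[III.3]{BK}, \cite{Is}. They satisfy two-out-of-three and are stable under base change, finite limits, and $\Map(K,-)$ for finite-dimensional $K$. They induce equivalences on limits and pro-isomorphisms on homology.

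For a cosimplicial space $X$, recall that $\Tot_rX=\lim_{\Delta_{\le r}}X$ is also the limit of the punctured cube of cofaces indexed by the nonempty subsets of $\{0,\ldots,r\}$.

\begin{dfn}
An augmented cosimplicial space $X=(X^{-1}\to X^\bullet)$ \emph{has descent} if $X^{-1}\to\Tot_rX$ is a pro-equivalence.
\end{dfn}

Whenever we say that the members of a class have descent, we mean this \emph{uniformly}: $r'$ can be chosen independently of the member, or equivalently, disjoint unions of members have descent. In the geometric sections, $r'$ will depend only on $j$, $r$, and $d$. By the \emph{fibres} of a map $X\to Y$ of augmented cosimplicial spaces we mean those over points of $Y^{-1}$.

\begin{lem}\label{lem:closure}
Split augmented cosimplicial spaces have descent. Descent is inherited by finite limits, by filtered colimits, and by $\Map(K,-)$ for complexes $K$ of bounded dimension. Moreover:
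\begin{enumerate}
\item If for each $j$ there is a levelwise $j$-connected map from $X$ to an object with descent, then $X$ has descent.
\item If the fibres of $f\colon X\to Y$ have descent, then $X^{-1}\to Y^{-1}\times_{\Tot_rY}\Tot_rX$ is a pro-equivalence. In this case descent for $Y$ implies descent for $X$. The converse holds if all the maps $\Tot_rf$ are surjective on components.
\end{enumerate}
\end{lem}

\begin{proof}
The $\Tot$-tower of a split object is pro-constant. The claim on filtered colimits follows from uniformity and the compactness of discs, and the other two closure properties were recalled above. For (i), use that $\Tot_r$ lowers connectivity by at most $r$. The first claim in (ii) holds because a lifting problem over a disc takes place in a single fibre over $Y^{-1}$. The second follows by base change and composition. For the converse, two-out-of-three shows that the base change of $Y^{-1}\to\Tot_rY$ to $\Tot_rX$ is a pro-equivalence, and every disc in $\Tot_rY$ lifts to $\Tot_rX$.
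\end{proof}

We call a levelwise union of components $X\subset Y$ \emph{saturated} if all structure maps of $Y$ preserve and reflect membership in $X$. The fibres of $X\subset Y$ are then constant, so $X$ inherits descent from $Y$.

\subsection{Cosimplicial acyclic spaces}\label{sec:acyclic}
The iterated codegeneracies out of $X^s$ form an $s$-cube $\square^sX$. The limit of its punctured cube is the matching space $\sM^s$. Given a basepoint, we write $\Phi^sX$ for the total fibre, that is, the fibre of $X^s\to\sM^s$. The group $\pi_1X^s$ acts on $\pi_j\Phi^sX=\pi_{j+1}(\sM^s,X^s)$.

\begin{lem}\label{lem:strict}
Let $X$ be a pointed cosimplicial space such that each $X^s$ is acyclic and $\pi_1X^s$ acts trivially on $\pi_j\Phi^sX$ for $1\le j\le s$. Then $\square^sX$ is $(s+1)$-cartesian for all $s\ge1$.
\end{lem}

\begin{proof}
We induct on $s$. For $1\le t<s$, the $t$-dimensional faces of $\square^sX$ that contain the final vertex are copies of $\square^tX$, so they are $(t+1)$-cartesian. The map $\sM^s\to X^0$ is a composite of base changes of the maps $X^t\to\sM^t$, so it is $2$-connected. As $X^s\to X^0$ has a section, the map $X^s\to\sM^s$ is $1$-connected.

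We claim that $\widetilde H_j(\sM^s)=0$ for $j\le s+1$. For $s=1$ we have $\sM^1=X^0$. For $s\ge2$, replace the initial vertex of $\square^sX$ by $\sM^s$. The resulting cube is cartesian, so by the dual Blakers--Massey theorem \cite[Theorem 2.6]{G2} it is $k$-cocartesian, where $k$ is the minimum of $s-1+\sum_\alpha(t_\alpha+1)$ over all partitions $s=\sum_\alpha t_\alpha$ with at least two parts. Thus $k=2s+1$. All other vertices are acyclic, so the total cofibre of the cube of reduced chains is $\Sigma^s\widetilde C_*(\sM^s)$, and the claim follows.

We conclude that $H_j(\sM^s,X^s)=0$ for $j\le s+1$. By the relative Hurewicz theorem and the triviality of the action, $\pi_j(\sM^s,X^s)$ vanishes in the same range.
\end{proof}

\begin{prop}\label{prop:bousfield}
Let $X$ be a cosimplicial space such that each $X^s$ is acyclic and $\square^sX$ is $(s+1)$-cartesian for $s\ge1$. Then the maps $\Tot_rX\to\Tot_{r-1}X$ are $1$-connected, and the towers $\{\widetilde H_j(\Tot_rX)\}_r$ are pro-trivial, uniformly in $X$.
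\end{prop}

\begin{proof}
The fibres of $\Tot_rX\to\Tot_{r-1}X$ are spaces of extensions, from $\partial\Delta^r$ to $\Delta^r$, of maps into the $r$-connected space $\Phi^rX$. This gives the first claim.

For the second, put $G=\pi_1X^0$. The maps $X^s\to X^0$ are $2$-connected, so taking fibres over $\mathrm BG$ gives a cosimplicial $G$-space $\widetilde X$ with simply connected levels and matching spaces. Let $\cD$ be the category of chain complexes of abelian groups with $G$-action. For a $G$-space $Y$, put
\[C(Y)=\{\tau_{\le m}C_*(Y)\}_m\in\Pro(\cD).\]
Call a cosimplicial $G$-space $Y$ \emph{convergent} if $C(\Tot\,Y)\to\Tot\,C(Y^\bullet)$ is an equivalence in $\Pro(\cD)$. This notion has three formal properties.
\begin{enumerate}[label=(\arabic*)]
\item Objects that are cosimplicially homotopy equivalent to constant ones are convergent, because levelwise functors preserve cosimplicial homotopies.
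\item Finite products of convergent objects are convergent. Indeed, $C$ takes products to tensor products, the tensor product of $\Pro(\cD)$ preserves limits in each variable, and $\Delta^{\mathrm{op}}$ is sifted.
\item A pullback $Y_1\times_{Y_0}Y_2$ of convergent objects is convergent if $\Tot\,Y_0$ and all $Y_0^s$ are simply connected. Indeed, for a pullback of spaces over a simply connected base, the Eilenberg--Moore map $C_*(Y_1\times_{Y_0}Y_2)\to\Tot_mC_*(Y_1\times Y_0^{\times\bullet}\times Y_2)$ is $m$-connected. So $C$ of the pullback is the totalisation of $C$ of the cobar construction. Apply this to each level and to the totalisations, use (2), and exchange limits.
\end{enumerate}
Fix $r\ge1$ and write $\widetilde\sM$ for the $r$th matching space of $\widetilde X$. For a subcomplex $K\subset\Delta^r$, define a cosimplicial $G$-space by
\[Y(K)^s=(\widetilde X^r)^{K_s}\times_{\widetilde\sM^{K_s}}\widetilde\sM^{\Delta^r_s}.\]
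Its levels are products of copies of $\widetilde X^r$ and $\widetilde\sM$, so they are simply connected. Its totalisation fibres over $\widetilde\sM$ with fibre $\Map(K,\Phi^rX)$, so it is simply connected if $K\subset\partial\Delta^r$. If $K$ is empty or a simplex, then $Y(K)$ is convergent by (1), since $\Delta^r$ can be contracted by simplicial homotopies that preserve $K$. We have $Y(K\cup K')=Y(K)\times_{Y(K\cap K')}Y(K')$, so by (3) and induction all $Y(K)$ are convergent. The coskeleta of $\widetilde X$ satisfy
\[\cosk_r\widetilde X\simeq\cosk_{r-1}\widetilde X\times_{Y(\partial\Delta^r)}Y(\Delta^r),\]
and $\cosk_0\widetilde X$ is constant, so they are convergent too. Since $\cosk_r\widetilde X$ has totalisation $\Tot_r\widetilde X$ and agrees with $\widetilde X$ in levels $\le r$, we obtain $\lim_rC(\Tot_r\widetilde X)\simeq\Tot\,C(\widetilde X^\bullet)$.

Now take $G$-orbits and pass to Postnikov towers once more. Both operations are exact, so they preserve limits of pro-objects. This gives $\lim_rC(\Tot_rX)\simeq\Tot\,C(X^\bullet)\simeq\bfZ$, as claimed. Uniformity follows by running the argument for a family of examples at once, with $\mathrm BG$ replaced by a disjoint union.
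\end{proof}

\subsection{A criterion for descent}\label{sec:criterion}
Recall that a map is acyclic if all its fibres are acyclic.

\begin{prop}\label{prop:criterion}
An augmented cosimplicial space $E$ has descent if it satisfies the following.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item There is a levelwise acyclic map $E\to L$, where $L^{-1}\simeq\Tot_rL$ for all $r\ge1$, and each choice of basepoint in $L^{-1}$ makes $L$ a diagram of infinite loop spaces.
\item For all $x\in E^{-1}$ and $1\le j\le s$, the group $\pi_1(E^s,x)$ acts trivially on $\pi_j(\Phi^sE,x)$.
\item There are pointed augmented cosimplicial spaces $A_1,A_2$ and two commuting pairings $A_i\times E\to E$, in which the basepoints act as the identity, such that for all $x\in E^{-1}$ the fibres of the orbit maps $A_i\to E$ of $x$ have descent.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:closure} (ii), it suffices to prove descent for a fibre $X$ of $E\to L$. All its levels are acyclic, including $X^{-1}$. Choose $x\in X^{-1}$ and consider, for $1\le j\le s$, the exact sequence
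\[\pi_{j+1}\Phi^sL\longrightarrow\pi_j\Phi^sX\longrightarrow\pi_j\Phi^sE.\]
The group $\pi_1X^s$ acts trivially on the outer terms, and the first map has central image. So for $y\in\pi_j\Phi^sX$, the function $\gamma\mapsto\gamma(y)y^{-1}$ is a homomorphism from the perfect group $\pi_1X^s$ to an abelian group, and hence trivial. Lemma \ref{lem:strict} and Proposition \ref{prop:bousfield} therefore apply. The spaces $X_r=\Tot_rX$ are connected and form a pro-acyclic tower. The groups $\pi_1X_r$ form a tower of surjections, so they are perfect.

Let $r\ge1$ and let $Z_r$ be the fibre of $X^{-1}\to X_r$ at $x$, with basepoint $z$. We have to show that the towers $\{\pi_jZ_r\}_r$ are pro-trivial. By (D1), $Z_r$ is also the fibre of $E^{-1}\to\Tot_rE$. Let $Z_{i,r}$ be the fibre of $A_i^{-1}\to\Tot_rA_i$. The pairings induce commuting pairings $Z_{i,r}\times Z_r\to Z_r$. By (D3) and Lemma \ref{lem:closure} (ii), the orbit maps $Z_{i,r}\to Z_r$ are pro-equivalences.

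We first show that $Z_r$ is connected. The group $\pi_1X_r$ acts transitively on $\pi_0Z_r$, and its action commutes with the pairings. The sets $\pi_0Z_r$ form a tower of surjections, so the maps $\pi_0Z_{i,r}\to\pi_0Z_r$ are onto. Given $a,b\in\pi_1X_r$, choose $u_i\in\pi_0Z_{i,r}$ with $az=u_1z$ and $bz=u_2z$. Then
\[abz=u_2az=u_2u_1z=u_1u_2z=u_1bz=baz.\]
So all commutators fix $z$. As $\pi_1X_r$ is perfect, $Z_r$ is connected.

Now let $j\ge1$ and assume that the homotopy groups of $Z_r$ below degree $j$ are pro-trivial. Take the Moore--Postnikov factorisation $X^{-1}\to X_r'\to X_r$ whose first map has the $(j-1)$-connected cover of $Z_r$ as its fibre. The second map is a pro-equivalence, so the tower $H_{j+1}(X_r',X^{-1})$ is pro-trivial. By the relative Hurewicz theorem, this is the tower of quotients of $\pi_jZ_r$ by the action of $\pi_1X^{-1}$. The existence of the pairing shows that this action fixes the image of $\pi_jZ_{1,r}$, which contains the image of $\pi_jZ_{r'}$ for $r'\gg r$. So $\pi_jZ_{r'}\to\pi_jZ_r$ factors through the quotient, and $\{\pi_jZ_r\}_r$ is pro-trivial. Every step of this argument is uniform.
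\end{proof}

\section{Parallel $2$-handles}\label{sec:handles}
We now construct the cosimplicial spaces to which Proposition \ref{prop:criterion} will be applied, and prove the facts about embedding spaces that are needed to verify (D2) and (D3). In this section and the next, we assume $d\ge6$ and write
\[n=\lfloor d/2\rfloor\quad\text{and}\quad q=d-n-1.\]
We often use handle trading \cite[Theorem 3]{Wa1}: a compact $d$-dimensional triad $H$ for which $(H,\partial_1H)$ is $k$-connected, with $k\le d-4$, has handle dimension at most $d-k-1$.

\subsection{Markings and faces}\label{sec:markings}
A \emph{marking} of a $(d-1)$-manifold $P$ is an embedding $R=S^1\times[0,1]\times D^{d-3}\subset P$ whose core is nullhomotopic in $P$. A $d$-manifold $V$ is marked if its boundary is. For a finite union $J\subset(0,1)$ of disjoint closed intervals, we put
\[V_J=V\cup(D^2\times J\times D^{d-3}),\]
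and we write $P_J$ for the corresponding surgery on $P$. Inverting the isotopy equivalences in the poset of such $J$ gives the augmented simplex category \cite[Proposition 2.19]{AF}. So we obtain an augmented cosimplicial manifold $V^\bullet$, in which $V^s$ is $V$ with $s+1$ parallel $2$-handles attached. It has two important features.
\begin{enumerate}
\item The cube $\square^sV$ arises from $V^s$ by attaching $s$ disjoint $3$-handles, one for each gap in $J$.
\item As a diagram of \emph{spaces}, $V^\bullet$ is split. Indeed, it is the \v Cech conerve of $V\to V\cup e^2$, and a nullhomotopy of the circle gives a retraction of this map.
\end{enumerate}

A \emph{face} of $P$ is a compact connected codimension $0$ submanifold $F\subset P$ such that $F\cap R=S^1\times[0,1]\times\delta$, for a disc $\delta\subset\partial D^{d-3}$, is a marking of $\partial F$. Then $F^\bullet\subset\partial V^\bullet$, and $V^\bullet\cong V\cup_F(F^\bullet\times I)$. A cobordism $U$ relative to the boundary that starts at $F$ is marked along its side, and
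\begin{equation}\label{equ:gluing}
(V\cup_FU)^\bullet\cong V^\bullet\cup_{F^\bullet}U^\bullet.
\end{equation}
Faces are easy to come by. Regular neighbourhoods of disjoint $2$-discs that bound parallel copies of the core are disjoint faces. Joining these by tubes to given disjoint connected submanifolds turns the latter into faces, without changing their isotopy classes.

\subsection{Moduli spaces}
For a closed marked $P$, gluing on handles makes the moduli spaces of nullbordisms of the $P_J$ into the augmented cosimplicial space $\cM(P)$ of the introduction.

Let $B$ be a finite complex with a map to $\BO$. A \emph{$B$-structure} on a manifold is a lift of its stable tangent classifier to $B$. If $P$ has a $B$-structure, we attach the handles to $B$ along $R\to B$ and get a diagram $B^\bullet$ of spaces over $\BO$. It is split as a diagram of spaces, though in general not over $\BO$. Let $\cM_B(P)^s$ be the moduli space of $B^s$-nullbordisms $V$ of $P^s$. The structure maps attach the same cells to $V$ and to $B^s$ and do not change fundamental groupoids. Conditions on the connectivity of $V\to B^s$ therefore define saturated subobjects.

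Let $H$ be a compact $d$-dimensional triad with $\partial_0H\subset P\setminus R$, and put $P'=(P\setminus\partial_0H)\cup\partial_1H$. Gluing in $H$ gives a map $\cM(P')\to\cM(P)$, whose fibre over $V$ is $\Emb(H,V^\bullet)$ by isotopy extension; see \cite[Section 2]{GK}. If $H$ has a $B$-structure, the fibre of $\cM_B(P')\to\cM_B(P)$ is
\[\Emb_B(H,V^\bullet)=\mathrm{fib}\big(\Emb(H,V^\bullet)\to\Lift(H,B^\bullet)\big),\]
where $\Lift(H,B^s)$ is the space of $B^s$-structures on $H$ relative to $\partial_0H$.

\begin{lem}\label{lem:embdescent}
If $H$ has handle dimension at most $d-3$, then $\Emb(H,V^\bullet)$ and $\Emb_B(H,V^\bullet)$ have descent.
\end{lem}

\begin{proof}
We use Lemma \ref{lem:closure} throughout. The fibres of the map $\mathrm{Conf}_k(V^\bullet)\to\mathrm{Conf}_{k-1}(V^\bullet)$ of ordered configuration spaces have the form $(V\setminus x)^\bullet$, so they are split. Hence $\mathrm{Conf}_k(V^\bullet)$ has descent. So do the source and target of
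\[\mathrm{Conf}_k(V^\bullet)_{h\Sigma_k}\longrightarrow\big[\lim\nolimits_{S\subsetneq\{1,\ldots,k\}}\mathrm{Conf}_S(V^\bullet)\big]_{h\Sigma_k},\]
as one sees by fibring them over $\mathrm B\Sigma_k$. For $k\ge2$, the fibres of $T_k\Emb(H,V^\bullet)\to T_{k-1}\Emb(H,V^\bullet)$ are spaces of lifts along this map, defined on a pair of complexes of dimension at most $kd$; see \cite[Section 5.5]{KK} or \cite{We1}. The first stage is the space of lifts of $H\to\BO(d)$ to $V^\bullet$ relative to $\partial_0H$. So each $T_k\Emb(H,V^\bullet)$ has descent. The map $\Emb(H,V^s)\to T_k\Emb(H,V^s)$ is $(k+4-d)$-connected \cite{GW,GK}, so $\Emb(H,V^\bullet)$ has descent. Finally, $\Lift(H,B^\bullet)$ has descent because $B^\bullet$ does.
\end{proof}

\subsection{Connectivity estimates}
We recall the multiple disjunction theorems. Parts (i) and (ii) below are \cite[Theorems A and E]{GK}, together with the remarks following the latter. Part (iii) is the main result of \cite{G1}, in the form of \cite[Theorem 2.9]{GKK}.

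\begin{thm}[Goodwillie, Goodwillie--Klein]\label{thm:disjunction}
Let $H$ have handle dimension $p\le d-3$. Let $V_\ast$ be the $r$-cube obtained from a $d$-manifold $V$ by attaching disjoint handles of indices $k_1,\ldots,k_r\ge3$ away from $\partial_0H\subset\partial V$, and put $\Sigma=\sum_i(k_i-2)$.
\begin{enumerate}
\item For $r\ge1$, the cube $\Emb(H,V_\ast)$ is $(1-p+\Sigma)$-cartesian.
\item The $(r+1)$-cube $\Emb(H,V_\ast)\to\Imm(H,V_\ast)$ is $(d-2p-1+\Sigma)$-cartesian.
\item For $H\subset V$, the cube $\CE(H,V_\ast)$ of concordance embeddings is $(d-p-2+\Sigma)$-cartesian.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:low}
Let $s\ge0$, let $V$ be a $B^s$-nullbordism of $P^s$ that is $n$-connected over $B^s$, and let $V_\ast$ be the $s$-cube of its codegeneracies. If $H$ has handle dimension $p\le q$, then $\Emb_B(H,V_\ast)$ is $(s+n-p)$-cartesian.
\end{lem}

\begin{proof}
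Consider the maps of $s$-cubes
\[\Emb(H,V_\ast)\longrightarrow\Imm(H,V_\ast)\longrightarrow\Lift(H,V_\ast)\longrightarrow\Lift(H,\square^sB).\]
The first is $(d-2p-1+s)$-cartesian by Theorem \ref{thm:disjunction} (ii), and $d-2p-1\ge n-p$. By immersion theory, the second passes from lifts over $\BO(d)$ to lifts over $\BO$. So it is $(d-1-p)$-connected for $s=0$ and cartesian for $s\ge1$. The $(s+1)$-cube $V_\ast\to\square^sB$ is strongly cocartesian, with one $n$-connected initial edge and $s$ initial edges that are $2$-connected. It is thus $(n+s)$-cartesian by the Blakers--Massey theorem \cite[Theorem 2.3]{G2}, and the third map is $(n+s-p)$-cartesian. Now compose and take fibres.
\end{proof}

For $d=2n$ this misses the handles of dimension $n$. They can be treated in the presence of a copy of $W_{1,1}=(S^n\times S^n)\setminus\interior D^{2n}$. We always give $S^n\times S^n$ the $B$-structure induced by its stable framing as a hypersurface in $\mathbf R^{2n+1}$.

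\begin{lem}\label{lem:middle}
Let $d=2n$. Let $V'$ be a compact marked $B$-manifold that is connected, is $n$-connected over $B$, and contains a copy of $W_{1,1}$. Let $V$ arise from $V'$ by attaching an $n$-handle with $B$-structure away from the marking, and let $H\subset V$ be the dual handle. Then $\Phi^s\Emb_B(H,V^\bullet)$, taken at the inclusion, is $(s-1)$-connected for $s\ge1$.
\end{lem}

\begin{proof}
Let $D\subset V$ be the core of $H$ and put $\pi=\pi_1B$. Each element of $\pi_{n+1}(B,V)$ determines a regular homotopy class of framed immersions $S^n\looparrowright V$, with intersection and self-intersection numbers $\lambda$ and $\mu$. If $\mu$ vanishes, the class contains an embedding along which surgery is compatible with the $B$-structure \cite[Theorems 1.1 and 5.2]{Wa2}. The copy of $W_{1,1}$ provides classes $a,b$ disjoint from $D$ with $\lambda(a,b)=1$ and $\mu(a)=\mu(b)=0$.

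Since $\pi_n(B,V')=0$, some $g\in\pi_{n+1}(B,V)$ maps to the generator of $\pi_n(V,V')\cong\bfZ[\pi]$, so it has intersection number $1$ with $D$. By adding a multiple of $a$ we achieve $\lambda(g,b)=1$. By then adding a multiple of $b$ we achieve $\mu(g)=0$. As $n\ge3$, the Whitney trick represents $g$ by a framed embedded sphere that meets $D$ transversely in one point. Slide this point along $D$ into $\partial V$. The sphere becomes the union of a small disc in $\partial V$ transverse to $\partial D$ and a properly embedded $n$-disc $D'$ disjoint from $D$.

Let $V^-$ be the complement of a tubular neighbourhood of $D'$, so that $V$ is $V^-$ with an $n$-handle attached. The equation $\lambda(g,b)=1$ says that $b$ maps to a generator of $\pi_n(V,V^-)$. By the exact sequence of the triple, $V^-\to B$ is $n$-connected. A push-off of our sphere along its framing lies in $\partial V^-$ and meets $\partial D$ once. Attach an $(n+1)$-handle with $B$-structure along it. Call the result $V^+$ and the dual handle $H^+$. Then $V^+\to B$ is $n$-connected and $H^+$ has handle dimension $n-1$.

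The two handles cancel, so the composite $\cM_B(\partial(V^-\setminus H))\to\cM_B(\partial V^-)\to\cM_B(\partial V^+)$ is an equivalence. Hence
\[\Emb_B(H,(V^-)^\bullet)\simeq\Omega\Emb_B(H^+,(V^+)^\bullet),\]
and $\Phi^s$ of this is $(s-1)$-connected by Lemma \ref{lem:low}. By Theorem \ref{thm:disjunction} (i), the $(s+1)$-cube $\Emb(H,\square^sV^-)\to\Emb(H,\square^sV)$ is $k$-cartesian for $k=1-n+(n-2)+s=s-1$. Both sides map to the same cube $\Lift(H,\square^sB)$, so $\Phi^s\Emb_B(H,(V^-)^\bullet)\to\Phi^s\Emb_B(H,V^\bullet)$ is $(s-1)$-connected. The claim follows.
\end{proof}

\section{Descent for moduli spaces}\label{sec:moduli}
In this section we prove Theorem \ref{thm:descent}. We first reduce it to the proposition below, then modify the boundary $P$, and finally apply Proposition \ref{prop:criterion}, separately in even and in odd dimensions. Write $\cM^c_B(P)\subset\cM_B(P)$ for the saturated subobject of nullbordisms that are $(q+1)$-connected over $B^s$.

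\begin{prop}\label{prop:B}
If $B$ is a connected finite complex, then $\cM^c_B(P)$ has descent.
\end{prop}

\subsection{Proof of Theorem \ref{thm:descent}, assuming Proposition \ref{prop:B}}
Let $T_J=P\cup(D^2\times J\times D^{d-3})$ be the trace of the surgeries. Let $\cM'(P)_J$ be the space of nullbordisms $V$ of $P_J$ together with an extension of $P_J\subset V$ to a map $T_J\to V$ over $\BO$. These spaces form an augmented cosimplicial space with a forgetful map to $\cM(P)$, which is an equivalence in level $-1$.

We claim that it suffices to prove descent for $\cM'(P)$. For $J'\subset J$, the cobordism $T_{J',J}$ from $P_{J'}$ to $P_J$ is equivalent to the complement in $T_J$ of thin open neighbourhoods of the cores of the handles over $J'$. Given a nonempty $J$, choose two disjoint subintervals in each of its components. Let $J'$ be the union of the first ones and $J''$ that of the second ones. Then
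\[T_J\simeq T_{J',J}\cup_{T_{J'\cup J'',J}}T_{J'',J}.\]
A point of $\cM(P)_{J'}\times_{\cM(P)_{J'\cup J''}}\cM(P)_{J''}$ gives a nullbordism of $P_J$ with embeddings of $T_{J',J}$ and $T_{J'',J}$ that agree on $T_{J'\cup J'',J}$. It thus gives a point of $\cM'(P)_J$. This is natural as $J$ ranges over the nonempty unions of $r+1$ fixed intervals. We obtain a factorisation
\[\Tot_{2r+1}\cM(P)\longrightarrow\Tot_r\cM'(P)\longrightarrow\Tot_r\cM(P)\]
of the map in the tower, under $\cM(P)^{-1}$, and this proves the claim.

Let $\cS^s$ be the $\infty$-groupoid of finite complexes under $T^s$ and over $\BO$, with structure maps given by pushout. Without the maps to $\BO$ this diagram is split, since $T^\bullet$ is. Forgetting the maps to $\BO$ has constant fibres, because a map $B\cup_PT^s\to\BO$ under $T^s$ is the same as a map $B\to\BO$ under $P$. So $\cS$ has descent.

Passing to homotopy types defines a map $\cM'(P)\to\cS$. Its fibre over $B\in\cS^{-1}$ is the subobject of $\cM_B(P)$ on which $V\to B^s$ is an equivalence. The components of $B$ that miss the marking contribute a constant factor to this fibre, so we may assume that $B$ is connected. The fibre is then a saturated subobject of $\cM^c_B(P)$. It has descent by Proposition \ref{prop:B}, and so $\cM'(P)$ has descent by Lemma \ref{lem:closure} (ii).\qed

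\subsection{Preparing the boundary}

\begin{lem}\label{lem:prepare}
To prove Proposition \ref{prop:B}, we may assume that $P$ has disjoint faces $Q$, $F_1$, $F_2$ such that $Q$ is $q$-connected over $B$, and $F_1$, $F_2$, and $\partial Q$ are $2$-connected over $B$. For odd $d$, we may moreover replace $\cM^c_B(P)$ by the subobject of $\cM_B(P)$ on which $(V,Q^s)$ is $n$-connected.
\end{lem}

\begin{proof}
Starting from a collar on a small disc $\partial_0H\subset P$ near the marking, attach handles of index at most $q$ with $B$-structure to obtain a triad $H$ that is $q$-connected over $B$. This is possible by general position, since $2q<d$ and $B$ is finite. Put $P'=P\,\sharp\,\partial H$ and let $X\subset\cM_B(P')$ be the preimage of $\cM^c_B(P)$ under gluing in $H$. The fibres of $f\colon X\to\cM^c_B(P)$ have descent by Lemma \ref{lem:embdescent}. By Lemma \ref{lem:low}, the map of cubes $\square^sf$ is $s$-cartesian for all $s\ge0$. In other words, the $s$th relative matching map of $f$ is $s$-connected, so all $\Tot_rf$ are surjective on components. By Lemma \ref{lem:closure} (ii), it suffices to prove descent for $X$.

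The inclusion $\partial H\subset H$ is $n$-connected, so $\partial H$ is $q$-connected over $B$. Since $\partial H$ has dimension at least $5$, it contains a thickened $2$-complex $F$ that is $2$-connected over $B$. We may assume that $F$ contains the disc used for the connected sum. By general position, $\interior F$ contains two disjoint smaller copies $F_1,F_2$ of $F$ that miss this disc. Put $Q=\partial H\setminus\interior F$. The inclusions $Q\subset\partial H$ and $\partial Q\subset F$ are $(d-4)$-connected, and $d-4\ge q\ge2$. So $Q$, $F_1$, and $F_2$ have the required connectivities, and we make them into faces of $P'$ as in Section \ref{sec:markings}.

For even $d$ we have $X=\cM^c_B(P')$, as $V'\subset V'\cup H$ is $n$-connected. For odd $d$ and $V'\in X^s$, the manifold $V'\cup H$ is $(n+1)$-connected over $B^s$, while $Q^s\cup H$ is $n$-connected over $B^s$. Excision with local coefficients then shows that $(V',Q^s)$ is $n$-connected. So $X$ is a saturated subobject of the object in the statement.
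\end{proof}

From now on we fix such faces. Let $A_i\subset\cM_B(\partial(F_i\times I))$ be the saturated subobject of $h$-cobordisms from $F_i^s$ to itself, pointed by the cylinder. By \eqref{equ:gluing}, gluing along the disjoint faces $F_1$ and $F_2$ defines commuting pairings of $A_1$ and $A_2$ with all the moduli spaces below.

\subsection{Even dimensions}\label{sec:even}
Let $d=2n$, so that $q=n-1$. We define cobordisms $U_k\colon Q_k\leadsto Q_{k+1}$ relative to the boundary, starting with $Q_0=Q$. To obtain $U_k$, attach $n$-handles with $B$-structure to $Q_k\times I$ until the result is $n$-connected over $B$, and take the connected sum with $S^n\times S^n$. Each $Q_k$ is again $(n-1)$-connected over $B$. Put
\[P_k=(P\setminus Q)\cup Q_k\quad\text{and}\quad E=\operatorname{colim}_k\cM^c_B(P_k).\]
The cobordisms $P\leadsto P_k$ consist of $n$-handles, and $n\le d-3$. So the fibres of $\cM^c_B(P)\to E$ are filtered colimits of saturated subobjects of the spaces in Lemma \ref{lem:embdescent}. It therefore suffices to verify (D1)--(D3) for $E$.

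\subsubsection{Condition (D1)}
Let $\mathrm{Cob}(B)$ be the cobordism category of $d$-manifolds with $B$-structure. By \cite{GMTW}, its classifying space is naturally equivalent to $\Omega^{\infty-1}\mathrm{MT}(B)$, where $\mathrm{MT}(B)$ is a Thom spectrum over $B\times_{\BO}\BO(d)$. Let $L^s$ be the space of paths from $\varnothing$ to $P^s$ in $\mathrm{BCob}(B^s)$. The traces identify $L$ with the space of paths between two points that come from level $-1$. The functor $\mathrm{MT}(-)$ preserves colimits of spaces over $\BO$, and the cubes of cofaces of $B^\bullet$ are strongly cocartesian. Hence $L^{-1}\simeq\Tot_rL$ for $r\ge1$, and a point of $L^{-1}$ identifies $L$ with $\Omega^\infty\mathrm{MT}(B^\bullet)$.

Sending a nullbordism to the path it represents defines $E\to L$. If $L^{-1}$ is empty, then so are $E^{-1}$ and $\Tot_1E$, and descent is trivial. Otherwise $P$ has a $B$-nullbordism, which can be made $n$-connected over $B$ by surgery below the middle dimension. So all levels of all $\cM^c_B(P_k)$ are nonempty. In this situation, \cite[Theorem 1.5]{GRW} says that the map from the moduli space of $n$-connected nullbordisms to the path space becomes acyclic after passing to the colimit over connected sums with $S^n\times S^n$. We may perform these sums in a fixed disc away from the other handles. Then $E^s\to L^s$ is a filtered colimit of such maps, so it is acyclic.

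\subsubsection{Condition (D2)}
Let $\gamma\in\pi_1(E^s,x)$ and $y\in\pi_j(\Phi^sE,x)$ with $1\le j\le s$. Choose $k$ so that $x$ is represented by some $V\in\cM^c_B(P_k)^{-1}$ and $\gamma$ comes from $\cM^c_B(P_k)^s$. Then choose $m>k$ so that $y$ comes from $\cM^c_B(P_m)$. Put $U=U_k\cup\cdots\cup U_{m-1}$. By \eqref{equ:gluing} there is a pairing
\[\cM_B(P_k)\times\cM_B(\partial U)\longrightarrow\cM_B(P_m),\]
so $\gamma$ fixes the image of $\pi_j(\Phi^s\cM_B(\partial U),U)$. We show that this image contains $y$.

The map $\cM_B(\partial U)\to\cM_B(P_m)$ glues on $V$ along $Q_k$. The pair $(V,Q_k)$ is $(n-1)$-connected, so this map is a composite of attachments of handles of index at least $n$. All intermediate manifolds contain $U$, and hence a copy of $W_{1,1}$. They are $n$-connected over $B$, because $U$ is. For each attachment, $\Phi^s$ of the fibre is thus $(s-1)$-connected, by Lemma \ref{lem:middle} for index $n$ and by Lemma \ref{lem:low} for larger indices. So each attachment is surjective on $\pi_j\Phi^s$.

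\subsubsection{Condition (D3)}
The orbit map $A_i\to\cM^c_B(P_k)$ of $V$ glues on $V$ along $F_i$. Its fibre over $V'$ is thus a saturated subobject of $\Emb_B(V,(V')^\bullet)$, where $V$ is regarded as a triad with $\partial_1V=F_i$. The pair $(V,F_i)$ is $2$-connected, so this triad has handle dimension at most $d-3$ and Lemma \ref{lem:embdescent} applies. Passing to the colimit over $k$ gives (D3). This proves Proposition \ref{prop:B} for even $d$.

\subsection{Odd dimensions}
Let $d=2n+1$, so that $q=n$. We now allow the face $Q$ to vary. Let $\cN^s$ be the moduli space of compact $B^s$-manifolds $V$ with
\[\partial V=(P^s\setminus\interior Q^s)\cup Y,\]
where only the first part of the boundary is fixed, and both $Y\to B^s$ and $Y\subset V$ are $n$-connected. Passing to $Y$ defines a map
\[\rho\colon\cN\longrightarrow\cM^c_B(\partial Q)\]
to a moduli space of $2n$-manifolds, which has descent by Section \ref{sec:even}. By Lemma \ref{lem:prepare} we have to prove descent for the fibre of $\rho$ over $Q$, so it suffices to prove it for $\cN$. The space $\cN^{-1}$ is nonempty: attach handles of index at most $n$ to $(P\setminus\interior Q)\times I$ until the result is $n$-connected over $B$.

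Let $\sigma\colon\cN\to\cN$ be boundary connected sum with $S^n\times D^{n+1}$, performed in $Y$ near a point of $\partial Q$ away from the marking. Let $E$ be the colimit over iterating $\sigma$. Via $\rho$, a fibre of $\sigma^k$ maps to a fibre of a self-map of $\cM^c_B(\partial Q)$, and the latter fibre has descent. Once $Y$ is fixed, $\sigma^k$ attaches $k$ handles of index $n$. So the fibres of this map between fibres are saturated subobjects of spaces $\Emb_B(H,V^\bullet)$ in which $H$ has handle dimension $n+1\le d-3$. By Lemmas \ref{lem:embdescent} and \ref{lem:closure}, the fibres of $\cN\to E$ have descent. It remains to verify (D1)--(D3) for $E$.

\subsubsection{Condition (D1)}
We recall \cite[Theorem B]{LF}. Let $n\ge3$ and let $\Theta\colon(B',B'')\to(\BO(2n+1),\BO(2n))$ be a map from a $1$-connected pair with $B''$ connected. Fix a compact $2n$-dimensional $\Theta$-manifold with nonempty boundary. Consider the moduli space of its $\Theta$-nullbordisms $(V,Y)$ for which $Y\to B''$ is $n$-connected and $V\cup_YB''\to B'$ is $(n+1)$-connected. The theorem says that if this space is nonempty, then after inverting $\sigma$ it maps acyclically to the corresponding path space in the classifying space of the cobordism category of $\Theta$-manifolds with boundary.

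We take for $B'$ and $B''$ the pullbacks of $B^s$ to $\BO(2n+1)$ and $\BO(2n)$. A $\Theta$-structure is then a $B^s$-structure, and $B'$ and $B''$ may be replaced by $B^s$ in the two connectivity conditions. The map $V\cup_YB^s\to B^s$ is $(n+1)$-connected exactly when its section is $n$-connected. Given that $Y\to B^s$ is $n$-connected, this holds exactly when $(V,Y)$ is $n$-connected. So the moduli space in the theorem is $\cN^s$. By \cite{Ge}, the classifying space is the infinite loop space of a cofibre of Thom spectra over $B''$ and $B'$. As a functor of $B^s$, this cofibre preserves colimits, so (D1) follows as in the even case.

\subsubsection{Condition (D2)}
We show that this holds already for $\cN$. Fix $(V,Y)\in\cN^{-1}$ and write $V^\bullet=V\cup_Y(Y^\bullet\times I)$. Let $\cH(-)$ denote the moduli space of $h$-cobordisms with a given incoming end. Its loop space at the cylinder is the concordance group $\mathrm C(-)$. A $B$-structure extends uniquely over an $h$-cobordism, so gluing on $V$ defines a map $\cH(Y^\bullet)\to\cN$. Its fibre is a saturated subobject of $\Emb_B(V,V^\bullet)$, where $\partial_1V=Y$. This triad has handle dimension at most $n$. By Lemma \ref{lem:low}, the map is therefore surjective on $\pi_j\Phi^s$ for $1\le j\le s$.

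Since $\partial Q$ is $2$-connected over $B$, it has a face $K$ with the same property. Write $Y^\bullet=Y\cup_K(K^\bullet\times I)$. Isotopy extension gives a fibre sequence
\[\mathrm C(K^\bullet\times I)\longrightarrow\mathrm C(Y^\bullet)\longrightarrow\CE(Y,Y^\bullet),\]
where $Y$ is regarded as a triad with $\partial_1Y=K$. This triad has handle dimension at most $2n-3$, so $\Phi^s\CE(Y,Y^\bullet)$ is $s$-connected by Theorem \ref{thm:disjunction} (iii). It follows that the composite $\cH(K^\bullet\times I)\to\cH(Y^\bullet)\to\cN$ is surjective on $\pi_j\Phi^s$ for $1\le j\le s$.

This composite is the orbit map of a pairing $\cH(K^\bullet\times I)\times\cN\to\cN$. The pairing glues one side of the $h$-cobordism to the fixed part of the boundary, along a collar on $K^\bullet\subset\partial Q^\bullet$. So $\pi_1\cN^s$ acts trivially on the image, which proves (D2).

\subsubsection{Condition (D3)}
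Consider the fibre over $(V',Y')$ of the orbit map $A_i\to\cN$ of $(V,Y)$. Via $\rho$, it maps to the space of paths from $Y$ to $Y'$ in $\cM^c_B(\partial Q)$, which has descent. The fibres of this map are saturated subobjects of $\Emb_B(V,(V')^\bullet)$ with $\partial_1V=F_i$. They have descent by Lemma \ref{lem:embdescent}, since $(V,F_i)$ is $2$-connected. Passing to the colimit over $\sigma$ gives (D3). This completes the proof of Proposition \ref{prop:B}, and hence that of Theorem \ref{thm:descent}.

\section{Convergence results}\label{sec:convergence}
It remains to deduce the results on embedding calculus. We will use that $T_k\Emb(-,N)$ is polynomial of degree at most $k$ \cite{We1}: removing $k+1$ or more disjoint closed subsets from the source, away from $\partial_0M$, produces a cartesian cube.

\subsection{Proof of Theorem \ref{thm:convergence}}
By handle trading, $M$ is built on $\partial_1M$ from handles of index at least $2$. The $2$-handles are attached along circles that are nullhomotopic in $M$, and hence in $\partial_1M$. We prove (i) for all triads with such a decomposition, by induction on the number of $2$-handles. If there are none, this is the theorem of Goodwillie, Klein, and Weiss.

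Otherwise, a slightly thinner copy of one $2$-handle gives a marking of $\partial_1M$. Let $M_J$ be the result of removing $D^2\times J\times D^{d-3}$ from $M$. Restriction of embeddings makes the spaces $\Emb(M_J,N)$ into an augmented cosimplicial space $\Emb(M_\bullet,N)$. If $N$ is compact, this is the fibre over $N$ of a map from $\cM(P)$, with $P=(\partial N\setminus\partial_0M)\cup\partial_1M$, to the constant diagram on the moduli space of nullbordisms of $\partial N$. So it has descent by Theorem \ref{thm:descent}. Since descent is uniform, the same follows for noncompact $N$ by exhausting $N$ by compact submanifolds. Thus the top map in the square
\[\begin{array}{ccc}
\Emb(M,N)&\longrightarrow&\Tot\,\Emb(M_\bullet,N)\\
\downarrow&&\downarrow\\
T_\infty\Emb(M,N)&\longrightarrow&\Tot\,T_\infty\Emb(M_\bullet,N)
\end{array}\]
is an equivalence. So is the bottom map, since $T_k\Emb(M,N)\simeq\Tot_rT_k\Emb(M_\bullet,N)$ for $r\ge k$. For $s\ge0$, the triad $M_s$ is built on its free boundary from $s$ handles of index $3$ and the other handles of $M$. It has one $2$-handle fewer, and the remaining attaching circles are still nullhomotopic. So the right-hand map is an equivalence by induction, and (i) follows.

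For (ii), fix a smooth structure on $N$. Add to $M$ a collar on a compact smooth neighbourhood of $e(\partial_0M)$ in $\partial N$. This changes neither the hypothesis nor the spaces in question, so we may assume that $\partial_0M$ is a smooth submanifold of $\partial N$. The smoothing theory argument at the start of \cite[Section 6.2.2]{KK} makes no use of the condition on $\partial_1M$. It shows that topological embedding calculus converges if the smooth one converges for every smoothing of $M$ relative to $\partial_0M$. This is the case by (i).\qed

\subsection{Proof of Theorem \ref{thm:sharp}}
The second statement follows from the first and Theorem \ref{thm:convergence}, since $(M,\partial_1M)$ is $1$-connected if $M$ has handle dimension at most $d-2$.

For the first statement, let $k\in G=\pi_1(\partial_1M)$ be a nontrivial element that dies in $M$. Put $C_0=(\partial_1M\times I)\,\natural\,(S^1\times D^{d-1})$, so that $\pi_1C_0=G*\langle x\rangle$ at our basepoint, and put $N_0=M\cup_{\partial_1M}C_0$. Let $C$ and $N$ arise from $C_0$ and $N_0$ by removing the interior of a disc $D\subset\interior C_0$. We will show that
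\begin{equation}\label{equ:pi1}
\pi_1\Emb(M,N)\longrightarrow\pi_1T_{m-1}\Emb(M,N),
\end{equation}
based at the inclusion, is not injective for any $m\ge1$.

As $d\ge5$, the class $k$ bounds an embedded disc in $M$. Thicken $m$ parallel copies of it to disjoint $2$-handles $h_1,\ldots,h_m$, and write $h_S$ for the union of those indexed by $S\subset\{1,\ldots,m\}$. Identify frame bundles with spaces of embeddings of $D$. Taking the complement of the disc maps $\Fr(C_0\cup h_S)\to\Fr(N_0)$ to the gluing map between the moduli spaces of nullbordisms of $\partial(C\cup h_S)$ and of $\partial N$. On fibres we get a map of $m$-cubes
\[\mathrm{fib}\big(\Fr(C_0\cup h_S)\to\Fr(N_0)\big)\longrightarrow\Emb(M\setminus h_S,N),\]
whose source has the same total fibre as the cube $\Fr(C_0\cup h_S)$.

Model the loop spaces $\Omega\Fr(C_0\cup h_S)$ by a cube of topological groups. Lift $x$ to $\tilde x\in\Omega\Fr(C_0)$, and lift $k$ to $\tilde k\in\Omega\Fr(C_0)$ using a framing that extends over the disc. Choose paths $k_i(t)$ from $\tilde k$ to $1$ in $\Omega\Fr(C_0\cup h_i)$. The iterated commutator
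\[(t_1,\ldots,t_m)\longmapsto[k_m(t_m),[\,\cdots[k_1(t_1),\tilde x]\cdots]]\]
lies in the group for $S=\{i\mid t_i>0\}$, and it equals $1$ if some $t_i$ does. So it is a point in the total fibre. The resulting element of $\pi_1\Emb(M,N)$ comes from the total fibre of the cube $\Emb(M\setminus h_S,N)$, so it lies in the kernel of \eqref{equ:pi1}.

Its image in $\pi_0\Diff_\partial(C)$ pushes $D$ along the loop $w_m=[k,[\cdots[k,x]\cdots]]$. This changes the homotopy class of an arc from $\partial D$ to $\partial_1M$ by $w_m$. The subgroup $G\subset G*\langle x\rangle$ is malnormal, so $w\notin G$ implies $[k,w]\notin G$. Hence $w_m\neq1$, and \eqref{equ:pi1} is not injective.

Suppose now that \eqref{equ:approx} is an equivalence. The group $\Gamma=\pi_1\Emb(M,N)$ and the homotopy groups of the spaces $T_m\Emb(M,N)$ are countable; see \cite[Section 6.1.1]{KK}. The $\lim^1$ of a tower of countable abelian groups is zero or uncountable \cite{Gr}, so the Milnor sequence gives $\Gamma\cong\lim_m\pi_1T_m\Emb(M,N)$. It follows that $\Gamma\cong\lim_m\Gamma/\Gamma_m$, where $\Gamma_m$ is the kernel of \eqref{equ:pi1}. The subgroups $\Gamma_m$ are nontrivial and have trivial intersection, so their sequence does not stabilise. This makes the limit uncountable, which is a contradiction.\qed

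\subsection{Proof of Corollary \ref{cor:codim2}}
By the pullback squares in \cite[Section 6.2.3]{KK}, it suffices to prove convergence for embeddings of the disc bundle $D(\xi)$, with $\partial_1D(\xi)=S(\xi)$. The Euler class is the connecting map $\pi_2(M)\to\pi_1(S^1)$ of the circle bundle. If it is onto, then $S(\xi)\subset D(\xi)$ is an isomorphism on fundamental groups, and Theorem \ref{thm:convergence} applies.\qed

\subsection{Proof of Corollary \ref{cor:disc}}
By \cite[Theorem A]{KKDisc}, the fibre depends only on $d$ and the tangential $2$-type. In particular, we may remove a disc and assume $\partial V\neq\varnothing$. Attach a $2$-handle along a small circle with the twisted framing, and write the result as $V'=V\cup_{\partial V}T$. The inclusion $\partial V\subset T$ is an equivalence on fundamental groupoids. By Theorem \ref{thm:convergence}, embedding calculus converges for embeddings into $V'$, relative to $\partial V'$, of the disjoint union of $T$ with any finite number of discs. The isotopy extension theorem for embedding calculus (\cite[Theorem 6.1]{KnK}; see \cite[Section 4.4]{KKDisc} for boundary conditions) therefore gives a fibre sequence
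\[T_\infty\Emb_\partial(V,V)\longrightarrow T_\infty\Emb_\partial(V',V')\longrightarrow T_\infty\Emb(T,V')\simeq\Emb(T,V').\]
Comparing it with the corresponding sequence of embedding spaces shows that the fibres in the statement agree for $V$ and $V'$. The universal cover of $V'$ is not spin, so the tangential $2$-type of $V'$ is determined by $\pi_1(V)$ and $w_1$.\qed

\end{document}
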